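\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\eb{\varepsilon}
\def\PP{\mathcal P}
\def\LL{\mathcal L}
\def\NN{\mathcal N}
\def\supp{\operatorname{supp}}
\def\Ree{\operatorname{Re}}
\def\Imm{\operatorname{Im}}
\def\ind{\operatorname{ind}^+}

\begin{document}
\title[Attractor dimension for a fixed smooth force]
{A fixed smooth force and Kraichnan's lower bound on the attractor
dimension for 2D Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every smooth bounded simply connected plane domain with
no-slip boundary conditions, and on every flat torus, there is a single
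time-independent $C^\infty$ force for which the global attractor of the
Navier--Stokes equations has Hausdorff dimension at least
$\nu^{-1+o(1)}=G^{1/2-o(1)}$ along a sequence of viscosities $\nu\to0$.
This is the number of degrees of freedom which Kraichnan's theory assigns
to a flow driven with a fixed amplitude at a fixed scale. The published
lower bounds in a fixed domain use forces which depend on $\nu$ and
oscillate on the viscous scale.

We tune a weak smooth vortex so that it amplifies a narrow band of
frequencies by a large power of $\nu^{-1}$, and couple it to a nearly
stagnant annulus. The coupling is negligible in $C^\infty$, but it
destabilizes $\nu^{-1+o(1)}$ modes of the annulus. On the torus the
exponent is optimal for equilibria of the regularity we construct.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{s1}

Heuristic theories of turbulence assign finitely many degrees of freedom to
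a viscous flow by counting the cells of dissipative size which fit into the
container. The theory of attractors makes this count precise: the long-time
dynamics takes place on a compact invariant set of finite dimension, see
\cite{BV,Tem}. How this dimension grows when the viscosity decreases, while
the container and the driving force stay the same, is a question which goes
back to Kolmogorov's seminar, see \cite{AK}.

We study it for the equations
\begin{equation}\label{NS}
\partial_tu+(u,\nabla)u+\nabla p=\nu\Delta u+f,\qquad \operatorname{div}u=0,
\end{equation}
in two settings.

{\it Case I.} $\Omega\subset\R^2$ is bounded, smooth and simply connected,
and $u|_{\partial\Omega}=0$.

{\it Case II.} $\Omega$ is a flat two-dimensional torus, and $u$ and $f$
have zero mean.

Let $\mathcal A_\nu$ be the global attractor in $L^2_\sigma(\Omega)$ and let
$G=|\Omega|\|f\|_{L^2}/\nu^2$ be the Grashof number. For large $G$ its
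fractal dimension satisfies
\begin{equation}\label{up}
\text{I: }\ \dim_f\mathcal A_\nu\le cG,\qquad
\text{II: }\ \dim_f\mathcal A_\nu\le cG^{2/3}(\ln G)^{1/3},
\end{equation}
see \cite{Tem,CFT}. Lower bounds are obtained from the inequality
\begin{equation}\label{low}
\dim_f\mathcal A_\nu\ge\dim_H\mathcal A_\nu\ge\ind(\bar u).
\end{equation}
Here $\bar u$ is any equilibrium and $\ind(\bar u)$ is the number of
eigenvalues of the linearization with positive real part, counted with
multiplicity. It holds because $\mathcal A_\nu$ contains a local unstable
manifold of that dimension, see \cite{BV}. Babin and Vishik \cite{BV83}
applied it to elongated tori. Liu \cite{Liu} obtained the bound $cG^{2/3}$
on the square torus from Kolmogorov flows, building on \cite{MS}. Kostianko,
Ilyin, Stone and Zelik \cite{KISZ} proved the same bound in Case I, using
large arrays of the unstable vortices of Vishik \cite{Vis,Al}.

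In \cite{Liu} and \cite{KISZ} the force changes with $\nu$. It creates each
unstable eddy directly, so it has to oscillate on the scale of that eddy.
Eddies of size $\ell$ require a force of $C^s$-norm at least
$\nu^2\ell^{-3-s}$. Thus forces bounded in $C^s$ produce in this way about
$\nu^{-4/(3+s)}$ unstable modes, and the exponent disappears as
$s\to\infty$. We know of no published lower bound which grows as $\nu\to0$
for a fixed force in a fixed domain. No such bound can hold for all forces:
by Marchioro's theorem \cite{Mar}, forcing in the lowest mode of the torus
gives a one-point attractor for every $\nu$.

Yet a fixed large-scale force is the setting of the theory of Kraichnan and
Batchelor \cite{Kr,Bat}. There the enstrophy flux does not depend on $\nu$,
so the dissipation length is of order $\nu^{1/2}$. The predicted number of
degrees of freedom, up to logarithms, is
$$
\nu^{-1}\sim G^{1/2},
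$$
see also \cite{DFJ,TB}. Our main result is that the attractor does reach
this size.

\begin{theorem}\label{Th.main}
In Case I and in Case II there exist a divergence free force
$f\in C^\infty(\overline\Omega)$ and a sequence $\nu_N\to0$ such that
\eqref{NS} with $\nu=\nu_N$ has an equilibrium $\bar u_N$ satisfying
$$
\|\bar u_N\|_{C^3}\le C\nu_N^{-1},\qquad
\ind(\bar u_N)\ge\nu_N^{-1+1/N}.
$$
In particular, for this one force,
$$
\limsup_{\nu\to0}\frac{\ln\dim_H\mathcal A_\nu}{\ln G}\ge\frac12 .
$$
The force can be taken arbitrarily small in $C^\infty$, with
$\operatorname{curl}f$ supported in any given disc.
\end{theorem}

The exponent is optimal for such equilibria. On the torus the bound
$\|\bar u\|_{C^3}\le C\nu^{-1}$ implies
$\ind(\bar u)\le C'\nu^{-1}(\ln\frac1\nu)^{1/2}$, see
Proposition~\ref{P.up}. The theorem does not close the gap between $G^{1/2}$
and \eqref{up}. It also concerns the global attractor rather than typical
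trajectories, for which see the numerical study \cite{CP}.

The proof rests on three ideas. Put $\eb=\nu^2$. After rescaling, $\eb$ is
the viscosity of a flow of order one.

The first idea is an {\it amplifier}. This is a weak radial flow whose
viscous dispersion function almost has a zero of arbitrarily high order at a
neutral frequency. On a band of width $\eb^\alpha$ around that frequency its
response to a source exceeds any prescribed power of $\eb^{-1}$. We create
the zero by placing small vorticity defects next to two critical layers. Two
layers with different shear rates are needed, because viscosity contributes
an imaginary part which has to be cancelled separately.

The second idea is to use a nearly stagnant annulus as a {\it reservoir} of
weakly damped modes. With a suitable slow rotation and a very weak shear, it
carries $\eb^{-1/2+5\alpha}$ wave packets whose frequencies lie in the band
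and are well separated. We couple them to the amplifier by a steady ripple.
The ripple has the wave length of the packets, but its amplitude is a high
power of $\eb$. Its cost in the force is therefore negligible in any given
$C^N$, and the gain of the amplifier makes up for its weakness.

The third idea lets us freeze the force. We give the amplifier the angular
wave number $m\sim\ln\frac1\eb$ and put it on a rigidly rotating ring. Its
field is then negligible outside a thin annulus. Its frequency is so high
that the rest of the flow can resonate only at large wave numbers, where we
prove a weighted stability estimate. So the construction can be repeated
next to all previous ones, and Baire's theorem gives one force.

Several ingredients are borrowed. Localized building blocks and an auxiliary
uniquely solvable equation are used in \cite{KISZ}. Our version of the
latter is a Grushin problem, see \cite{SZ}. The dispersion relation of a
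vorticity defect is that of \cite{BCY}, and small defects were used to
create instability in \cite{LL,LMZ}. Our weight is a regularization of the
one in Rayleigh's inflection point criterion. That a large resolvent makes a
spectrum sensitive to tiny perturbations is the basic principle of
pseudospectra \cite{TE}.

A toy model, which is not used in the proofs, explains the exponent. If we
use $\NN$ modes of a plane region, they are damped at rates up to $\eb\NN$.
An amplifier adds a common feedback:
$$
\dot a_j=-(i\sigma_j+\eb\NN)a_j+\gamma(a_1+\dots+a_\NN),\qquad 1\le j\le\NN .
$$
If the frequencies $\sigma_j$ are much more than $\gamma$ apart, the
eigenvalues are close to $\gamma-\eb\NN-i\sigma_j$. All of them are unstable
when $\gamma\gg\eb\NN$. A band of width one holds about $1/\gamma$ such
frequencies, so $\NN$ can be almost $\eb^{-1/2}=\nu^{-1}$.

Section \ref{s2} introduces a class of forces which the construction
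preserves. In Section \ref{s3} we build and tune the amplifier. The
auxiliary equation is solved in Section \ref{s4}. In Section \ref{s5} we add
the ripple and count the unstable eigenvalues. Section \ref{s6} contains the
proof of Theorem \ref{Th.main} and the upper bound.

\section{Preliminaries I. Radial flows and admissible forces}\label{s2}

We write $\nabla^\perp=(-\partial_2,\partial_1)$ and
$\{a,b\}=\nabla^\perp a\cdot\nabla b$, and $\|\cdot\|$ is the $L^2$-norm.
Stream functions vanish on $\partial\Omega$ together with their gradient in
Case I. In Case II they are normalized to have zero mean. A function $g$, of
zero mean in Case II, determines the force $f=\nabla^\perp\Delta^{-1}g$,
where $\Delta^{-1}$ is the Dirichlet or the periodic inverse. The field
$\bar u=\nu^{-1}\nabla^\perp\psi$ is an equilibrium of \eqref{NS} if and
only if
\begin{equation}\label{F}
g=F_\eb(\psi):=-\Delta^2\psi+\eb^{-1}\{\psi,\Delta\psi\},\qquad\eb=\nu^2 .
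\end{equation}
The number $\lambda/\nu$ is an eigenvalue of the linearization at $\bar u$
if and only if the operator
\begin{equation}\label{L}
\LL\phi:=(\lambda-\eb\Delta)\Delta\phi+B_\psi\phi,\qquad
B_\psi\phi:=\{\psi,\Delta\phi\}+\{\phi,\Delta\psi\},
\end{equation}
has a nontrivial kernel. We call $\psi$ nondegenerate if $\lambda=0$ is not
an eigenvalue.

A dilation of the space variable $X$ preserves the form of \eqref{F} and
\eqref{L}. So we may assume that the given disc is $\{|X|\le e^6\}$. In this
disc we use the coordinates
$$
X_1+iX_2=e^{y-ix},\qquad x\in\R/2\pi\mathbb Z,\qquad \xi:=e^{-2y},
$$
in which
$$
\Delta=\xi(\partial_x^2+\partial_y^2),\qquad
\{a,b\}=\xi(a_xb_y-a_yb_x),\qquad dX=\xi^{-1}dx\,dy .
$$
A prime denotes the derivative of a function of one variable. The Fourier
coefficients of $\phi$ in $x$ are denoted by $\phi_n(y)$.

Let $U(y)$ be a smooth angular velocity, zero for $y\ge1$ and constant near
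$y=-\infty$. Its stream function $\Psi_U$ is defined by $U=-\xi\Psi_U'$ and
by $\Psi_U=0$ outside the unit level $y=1$ (up to the normalization in
Case II). Then
\begin{equation}\label{rad}
\begin{gathered}
B_{\Psi_U}\phi=U\partial_x\Delta\phi-q_U\partial_x\phi,\qquad
q_U:=\xi(U''+2U')=4\xi^3U_{\xi\xi},\\
F_\eb(\Psi_U)=g_U:=\xi(U''+2U')' .
\end{gathered}
\end{equation}
Note that $g_U$ does not depend on $\eb$.

Let $\beta(s)=\exp(-1/(1-s^2))$ for $|s|<1$ and $\beta(s)=0$ otherwise. We
call a smooth function of one variable {\it polygonal} if its second
derivative is a finite sum of functions $c\beta((s-s_0)/r_0)$ with disjoint
supports. These supports are its {\it kinks}. A profile $U$ is polygonal if
it is polygonal as a function of $\xi$. A {\it hump} of $U$ is a component
of $\{U>0\}$ at both ends of which $U$ vanishes to infinite order.

\begin{definition}
A real function $g$ is {\it admissible} if $g=g_U+\tilde g$, where
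\begin{enumerate}
\item $U$ is polygonal, $\supp U\subset(-\frac12,\frac12)$ and
$\|\nabla\Psi_U\|_{C^3}<1$;
\item $\tilde g$ is smooth, $\pi$-periodic in $x$, has zero mean in $x$, and
is compactly supported in the annuli over the humps of $U$.
\end{enumerate}
\end{definition}

The first lemma says that $\tilde g$ can be balanced by a correction of
order $\eb$ to the flow.

\begin{lemma}\label{L.dense}
Let $g_U+\tilde g$ be admissible. Then $\tilde g$ is a $C^\infty$-limit of
functions $B_{\Psi_U}\psi_1$, where $\psi_1$ is real and has the properties
{\rm(2)}.
\end{lemma}

\begin{proof}
After truncating the Fourier series, it suffices to treat one hump $J$ and
one mode $e^{ilx}$ with $|l|\ge2$. We must show that the functions
$U(v''-l^2v)-(U''+2U')v$ with $v\in C_0^\infty(J)$ approximate every element
of $C_0^\infty(J)$ in $C^\infty(\R)$. By the Hahn--Banach theorem, we need
to check that a real compactly supported distribution $T$ which annihilates
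them vanishes in $J$.

In $J$ this distribution is a smooth solution of the adjoint equation. For
$v=e^{-y}T$ that equation reads
$$
(\varpi v')'=(l^2-1)\varpi v,\qquad \varpi=e^{2y}U^2 .
$$
If $v\not\equiv0$, then $\varpi vv'$ is strictly increasing. Hence it is
bounded below by a positive constant near the right end of $J$, or bounded
above by a negative constant near the left end. Since $\varpi$ is flat at
the ends, $v$ keeps its sign near that end and grows faster than any
negative power of the distance to it. This is impossible for a distribution
of finite order.
\end{proof}

From now on $\eb\to0$. The symbol $\PP$ denotes any quantity bounded by
$C(\ln\frac1\eb)^C$, and $O(\eb^\infty)$ means $O(\eb^j)$ for every $j$.

\begin{lemma}\label{L.loc}
Let $U(y)$ be real and $\Ree\lambda\ge\eb^{1/2}$. Suppose that
$(\lambda+U\partial_x-\eb\Delta)\omega=0$ in an annulus
$\mathcal R\subset\{|y|\le5\}$. Then on every concentric annulus at a
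distance at least $1/\PP$ from $\partial\mathcal R$ the $H^1$-norm of
$\omega$ is $O(\eb^\infty)\|\omega\|_{L^2(\mathcal R)}$.
\end{lemma}

\begin{proof}
For a radial cut-off function $\chi$, multiplication by $\chi^2\bar\omega$
gives
$$
\Ree\lambda\,\|\chi\omega\|^2+\eb\|\nabla(\chi\omega)\|^2
=\eb\|\omega\nabla\chi\|^2 .
$$
Apply this to any fixed number of nested cut-off functions. Each step gains
a factor $\PP\eb^{1/2}$.
\end{proof}

\section{Preliminaries II. The amplifier}\label{s3}

In Sections \ref{s3}--\ref{s5} we fix an admissible $g=g_{U_0}+\tilde g$, a
function $\psi_1$ as in Lemma \ref{L.dense}, and an integer $N\ge5$. We put
\begin{equation}\label{scales}
\alpha=\frac1{20N},\qquad \kappa=\eb^\alpha,\qquad
\gamma=\eb^{1/2}\kappa^{-3},\qquad S=\eb^{1/2}\kappa^{-1}.
\end{equation}
Choose a point between $\supp U_0$ and $\frac12$, and move it to $y=0$ by a
dilation. This changes norms only by constant factors. Now
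$\Omega\supset\{y\le5\}$. Fix $r>0$ so small that
$\supp U_0\subset(-1,-40r)$ and that $[-40r,40r]$ lies in the image of
$(-\frac12,\frac12)$.

\subsection{A tent with two defects}
Let $b_0(z)\ge0$ be a compactly supported polygonal function with three
narrow kinks of signs $+,-,+$. Between them it has slopes $s_+>0>s_-$, and
we require $s_+^2\ne s_-^2$. Fix a level $\zeta_0>0$ which lies above the
values of $b_0$ on the outer kinks and below its values on the middle kink.
This level is taken at two points $z_\pm$, where $b_0'=s_\pm$.

The potential $Q_*=b_0''/(b_0-\zeta_0)$ is smooth, compactly supported,
nonpositive and not identically zero. So $-\partial_z^2+Q_*$ has a simple
negative lowest eigenvalue with an eigenfunction $\varphi_*>0$. Rescaling
$z$, we make this eigenvalue equal to $-1$:
$$
(-\Lambda+Q_*)\varphi_*=0,\qquad \Lambda:=\partial_z^2-1 .
$$
Fix $h\in C_0^\infty$, supported inside the middle kink, with $h\ge0$ and
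$\int h\varphi_*=1$. Put $h_1=(b_0-\zeta_0)h$.

For a small $\delta>0$ we perturb the tent next to $z_\pm$:
$$
b(z)=b_0(z)+\delta^{5/2}\sum_\pm v_\pm\Big(\frac{z-z_\pm}\delta\Big).
$$
The functions $v_\pm(Y)$ are polygonal and supported in $(1,2)$. To choose
them, let $p$ be a given integer and consider the following functions of a
complex variable $w$, where $|w|\le c_0:=\frac12\min|s_\pm|$:
\begin{equation}\label{I01}
\begin{aligned}
I_0(w)&=-\sum_\pm\varphi_*(z_\pm)^2\int\frac{v_\pm''(Y)\,dY}{s_\pm Y-w},\\
I_1(w)&=2\sum_\pm s_\pm^2\varphi_*(z_\pm)^2
\int\frac{v_\pm''(Y)\,dY}{(s_\pm Y-w)^4}.
\end{aligned}
\end{equation}
In terms of the moments
$M_{\pm,j}=\varphi_*(z_\pm)^2\int v_\pm''(s_\pm Y)^{-j}dY$, the coefficients
of $w^j$ in $I_0$ and $I_1$ are
$$
-(M_{+,j+1}+M_{-,j+1})\quad\text{and}\quad
2\tbinom{j+3}3\big(s_+^2M_{+,j+4}+s_-^2M_{-,j+4}\big).
$$
Take $p+5$ sufficiently narrow disjoint kinks in $(1,2)$. By the Vandermonde
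determinant, we can prescribe the moments $M_{\pm,j}$ with $-1\le j\le p+3$
arbitrarily. We set those with $j=-1,0$ equal to zero, which makes $v_\pm$
compactly supported. Since $s_+^2\ne s_-^2$, there is a linear map
$$
\R^{2p}\ni t\mapsto(v_+,v_-)
$$
such that $t$ is the list of the first $p$ Taylor coefficients of $I_0$ and
of $I_1$. Below $|t|\le1$, and all estimates are uniform in $t$.

\subsection{The radial flow}
Fix three polygonal profiles.
\begin{itemize}
\item $P$ is positive on $(-r,r)$, zero elsewhere, equal to $1$ on
$[-\frac r2,\frac r2]$, and monotone on each side of this interval.
\item $P_1$ is positive on $(2r,4r)$, zero elsewhere, and equal to $1$ on
$[\frac{5r}2,\frac{7r}2]$.
\item $P_2$ is supported in $(\frac{5r}2,\frac{7r}2)$, has no kink
containing $3r$, and satisfies $P_2(3r)=0$, $P_2'(3r)=1$.
\end{itemize}
Fix a number $V\in(0,\frac12)$ and put
\begin{equation}\label{hatU}
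\hat U=U_0+VP+a\,b\big(\tfrac m2(1-\xi)\big)+\eb^{1/4}P_1+SP_2,
\qquad a=m^{-N-4}.
\end{equation}
The large integer $m$ is chosen below. The third term is the amplifier, and
it sits on the rigidly rotating ring $VP$. The last two terms form the
reservoir. For small $\eb$ the profile $\hat U$ is polygonal, and $(2r,4r)$
is one of its humps.

We also need a radial correction which balances the Reynolds stress of
$\psi_1$. Let $R(y)$ be the $x$-mean of
$\partial_x\psi_1\,\partial_y\psi_1$. The $x$-mean of
$\{\psi_1,\Delta\psi_1\}$ equals $\xi(\xi R')'$. Define $U_1$ by
$U_1'=-\xi R$ and $U_1=0$ for $y\ge-40r$. By \eqref{rad},
\begin{equation}\label{U1}
g_{U_1}=-\xi(\xi R')',\qquad \supp q_{U_1}\subset\supp U_0 .
\end{equation}
We set
\begin{equation}\label{L0}
U=\hat U+\eb U_1,\qquad q=q_{\hat U},\qquad
\LL_0=(\lambda+U\partial_x-\eb\Delta)\Delta-q\partial_x .
\end{equation}

Let $K\subset\{|y|\le C/m\}$ be the union of the kinks of the amplifier,
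including all kinks reserved for $v_\pm$. The positions and signs of all
other kinks do not depend on $\eb$, and we call these kinks fixed. Choose
$\mathsf s\in C_0^\infty(-2,2)$ with $|\mathsf s|\le1$, which vanishes on
$[-\frac r4,\frac r4]$ and equals, near each fixed kink, the sign of that
kink. Put
$$
J_0=\supp\mathsf s'\cup\{\tfrac r8\le|y|\le\tfrac r4\}.
$$
Choose $d_0\in(0,r/20)$ so that the $d_0$-neighbourhood of $J_0$ meets no
kink when $m$ is large. Let
$$
m_1=\lceil 2d_0^{-1}\ln\tfrac1\eb\rceil,\qquad
m=\lceil C_*\ln\tfrac1\eb\rceil,\qquad \mu=e^{-mr},
$$
where the constant $C_*$ is so large that
\begin{equation}\label{m}
mV\ge4m_1(1+\sup|U_0|),\qquad \mu\le\eb^{N+10}.
\end{equation}
Since $\mu$ is comparable to a fixed power of $\eb$, we can fix $p$ with
$\kappa^p\le\mu^{26}$. After that we fix $\delta$, and finally we let
$\eb\to0$.

We shall work in the rectangle
$$
\Pi=\{\tfrac\gamma2\le\Ree\lambda\le2\gamma,\ |\Imm\lambda+\sigma_0|\le\kappa\},
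\qquad \sigma_0=m(V+a\zeta_0).
$$
Note that $\sigma_0\to\infty$ and $\sigma_0\le\PP$.

\subsection{The dispersion function and its tuning}
For $|y|\le40r$ we introduce the notation
$$
z=my,\qquad U=V+aW(z),\qquad q=am^2\xi\,\mathsf q(z),
$$
and we write
$$
\lambda=-im(V+a\zeta),\qquad \hbar=\eb m/a .
$$
We extend $\mathsf q$ by zero to $z\in\R$. On bounded sets of $z$ we have
$W\to b$, $\mathsf q\to b''$ and $\xi\to1$ in $C^\infty$. If
$\phi=m^{-2}\varphi(my)e^{imx}$ and $\Theta=\Lambda\varphi$, then
\begin{equation}\label{OS}
\LL_0\phi=ima\,\xi e^{imx}
\big[(W-\zeta)\Theta+i\hbar\Lambda(\xi\Theta)-\mathsf q\varphi\big].
\end{equation}
We allow $\zeta=\zeta_0+\delta w$ with $|w|\le c_0$. Then
$|W-\zeta|\ge c\delta$ near $\supp\mathsf q$. For $\lambda\in\Pi$ we have
$|w|\le\PP\kappa$. Put
$$
Q=\frac{\mathsf q}{W-\zeta},\qquad H=-\Lambda+Q,\qquad
\tilde h=\frac{h_1}{W-\zeta},
$$
and let $\|\varphi\|_*=\sup_z e^{|z|}(|\varphi|+|\varphi'|)$.

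\begin{lemma}\label{L.border}
Let $\delta$ be small, and then let $\eb$ be small. Let $(h',h'')$ be either
$(\tilde h,h)$ or $(h,\tilde h)$. Then the problem
$$
H\varphi+Dh'=F,\qquad \int h''\varphi\,dz=s
$$
has a unique solution $(\varphi,D)\in H^1(\R)\times\mathbb C$, and
$$
\|\varphi\|_{H^1}+|D|\le C(\|F\|_{H^{-1}}+|s|),\qquad
\|\varphi\|_*+|D|\le C(\|e^{|z|}F\|_{L^1}+|s|).
$$
For $F=0$ and $s=1$ we have $\|\varphi-\varphi_*\|_*\le C\delta^{1/2}+o(1)$.
The constants $C$ do not depend on $\delta$.
\end{lemma}

\begin{proof}
For $Q=Q_*$ and $h'=h''=h$ the first estimate follows from the Fredholm
alternative. The second one follows by writing
$\varphi=\Lambda^{-1}(Q_*\varphi+Dh-F)$, since the kernel of $\Lambda^{-1}$
is $-\frac12e^{-|z|}$. Both estimates are stable under perturbations of the
potential which are small in $L^1$. Also $\tilde h-h=O(\delta)+o(1)$. So it
suffices to show that
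$$
\|Q-Q_*\|_{L^1}\le C\delta^{1/2}+o(1).
$$
The kinks of $b_0$ contribute $O(\delta)+o(1)$, and the defects contribute
$O(\delta^{1/2})+o(1)$. The remaining kinks contribute at most
$$
\frac Cm\int_{r/2\le|y|\le4r}\frac{|q|\,dy}{|U-V-a\zeta|}.
$$
In the reservoir the integrand tends to zero. On the sides of the ring the
denominator is at least $c(1-P+a)$. Since $1-P$ is smooth and monotone
there, the Landau--Kolmogorov interpolation inequality gives
$|q|\le C_\eta(1-P)^{1-\eta}$ for every $\eta>0$. Hence the integrand is at
most $C_\eta a^{-\eta}$, which is $O(m^{1/2})$ for small $\eta$. This part
is therefore $o(1)$.
\end{proof}

We now solve the direct problem
\begin{equation}\label{dir}
(W-\zeta)\Theta+i\hbar\Lambda(\xi\Theta)=\mathsf q\varphi+D^0h_1,\quad
\Lambda\varphi=\Theta,\quad \int h\varphi=1,
\end{equation}
and the transposed problem
\begin{equation}\label{adj}
(W-\zeta)\tilde\Theta+i\hbar\xi\Lambda\tilde\Theta=\tilde\varphi,\quad
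\Lambda\tilde\varphi=\mathsf q\tilde\Theta+\tilde Dh,\quad
\int h_1\tilde\Theta=1,
\end{equation}
by series in powers of $i\hbar$. With $\Theta_{-1}=\tilde\Theta_{-1}=0$,
the coefficients of the direct series are found from
$$
H\varphi_j+D^0_j\tilde h=\frac{\Lambda(\xi\Theta_{j-1})}{W-\zeta},\qquad
\int h\varphi_j=\delta_{j0},\qquad \Theta_j=\Lambda\varphi_j .
$$
Those of the transposed series are found from
\begin{gather*}
H\tilde\varphi_j+\tilde D_jh=Q\xi\Lambda\tilde\Theta_{j-1},\qquad
\int\tilde h\tilde\varphi_j
=\delta_{j0}+\int\tilde h\xi\Lambda\tilde\Theta_{j-1},\\
\tilde\Theta_j=\frac{\tilde\varphi_j-\xi\Lambda\tilde\Theta_{j-1}}{W-\zeta}.
\end{gather*}
The functions $\Theta_j$ are supported in the kinks. The functions
$\tilde\Theta_j$ are defined only away from the zeros of $W-\zeta$, and this
suffices for the recursion.

By Lemma \ref{L.border} and induction, the numbers $D^0_j$ and $\tilde D_j$
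are bounded by $\PP$. All the functions and each of their derivatives are
bounded by $\PP e^{-|z|}$. For $\tilde\Theta_j$ this holds where
$|W-\zeta|\ge c>0$. All coefficients are continuous in $t$, holomorphic in
$w$, and {\it real for real $w$}.

We truncate both series at an order so high that the first equations in
\eqref{dir} and \eqref{adj} hold up to $O(\mu^{30})$. The other equations
hold exactly. From now on $\varphi,D^0,\tilde\varphi,\tilde\Theta,\tilde D$
denote the truncated sums.

\begin{lemma}\label{L.tune}
Fix a sufficiently small $\delta$. For every small $\eb$ there exists $t$,
$|t|\le1$, such that
$$
\tilde D=-i\mu^{24}+O(\mu^{25})\qquad\text{for all }\lambda\in\Pi .
$$
\end{lemma}

\begin{proof}
Multiply the equation for $\tilde\varphi_0$ by $\varphi_*$, and the equation
for $\tilde\varphi_1$ by $\varphi_0$. This gives
$$
\tilde D_0=-\int(Q-Q_*)\tilde\varphi_0\varphi_*\,dz,\qquad
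\tilde D_1=\int\Theta_0\,\xi\Lambda\tilde\Theta_0\,dz .
$$
On a defect put $z=z_\pm+\delta Y$. Up to terms which tend to zero with
$\eb$, we have there
$$
W-\zeta=\delta(s_\pm Y-w+\delta^{3/2}v_\pm),\qquad
\mathsf q=\delta^{1/2}v_\pm''.
$$
Moreover, $\varphi_0$ and $\tilde\varphi_0$ are equal to
$\varphi_*(z_\pm)+O(\delta^{1/2})$, and $\tilde\varphi_0'=O(1)$,
$\Lambda\tilde\varphi_0=O(\delta^{-1/2})$. Therefore
$$
\Theta_0=\frac{\varphi_*(z_\pm)v_\pm''}{\delta^{1/2}(s_\pm Y-w)}+O(1),\qquad
\Lambda\tilde\Theta_0=\frac{2s_\pm^2\varphi_*(z_\pm)}
{\delta^3(s_\pm Y-w)^3}+O(\delta^{-5/2}).
$$
The kinks of $b_0$ contribute $O(\delta)+o(1)$ to $\tilde D_0$ and $O(1)$ to
$\tilde D_1$. The remaining kinks lie in $|z|\ge mr/2$ and contribute
$O(\PP\mu)$. Thus, uniformly for $|w|\le c_0$,
$$
\delta^{-1/2}\tilde D_0=I_0+O(\delta^{1/2})+o(1),\qquad
\delta^{5/2}\tilde D_1=I_1+O(\delta^{1/2})+o(1).
$$

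Write $\tilde D=\sum_je_jw^j$ and define
$$
\Phi(t)=\big(\delta^{-1/2}\Ree e_j,\ \delta^{5/2}\hbar^{-1}\Imm e_j
\big)_{0\le j<p}\in\R^{2p}.
$$
The Taylor coefficients of every $\tilde D_j$ are real. Hence $\Ree e_j$ and
$\hbar^{-1}\Imm e_j$ differ from the Taylor coefficients of $\tilde D_0$ and
$\tilde D_1$ by $O(\PP\hbar^2)$. By Cauchy's estimates and the definition of
$t$, we get $|\Phi(t)-t|\le\frac12$ once $\delta$ and then $\eb$ are small.
By Brouwer's theorem $\Phi$ takes every value of norm at most $\frac12$.

Since $\mu^{24}/\hbar\to0$, we can achieve $e_0=-i\mu^{24}$ and
$e_1=\dots=e_{p-1}=0$. For $\lambda\in\Pi$ the Taylor remainder is
$O((\PP\kappa)^p)=O(\mu^{25})$.
\end{proof}

We fix this $t$ and transfer the two approximate solutions to $\Omega$. Put
$$
E=ima\,\xi h_1(my)e^{imx},\qquad
\ell(\phi)=m^2\int h(z)\phi_m(z/m)\,dz .
$$

\begin{lemma}\label{L.modes}
For $\lambda\in\Pi$ there exist functions $\phi^0$ and $Z$, supported in
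$|y|<40r$ and proportional to $e^{imx}$ and $e^{-imx}$ respectively, with
the following properties.
\begin{enumerate}
\item $\ell(\phi^0)=1$, $\|\phi^0\|_{H^3}\le\PP$ and
$\|\LL_0\phi^0-D^0E\|\le\PP\mu^{30}$.
\item $\|Z\|\le\PP/\gamma$ and $\int ZE\,dX=2\pi ia$. For all $\phi\in H^4$,
$$
\Big|\int Z\LL_0\phi\,dX-2\pi ia\tilde D\,\ell(\phi)\Big|
\le\PP\mu^{30}\|\phi\|_{H^2}.
$$
\item In the window $|y-3r|\le\kappa$ the function $\phi^0$ is harmonic, and
\begin{gather*}
\phi^0_y=-(A+o(1))\frac{\mu^3}me^{imx},\qquad
Z_{xy}=-i(\tilde A+o(1))\frac{m^2a\mu^3}Ve^{-imx},\\
|\phi^0_x|\le C|\phi^0_y|,\qquad
m(|Z_x|+|Z_y|)+|Z_{xx}|+|Z_{yy}|\le C|Z_{xy}| .
\end{gather*}
The numbers $A,\tilde A\in[C^{-1},C]$ do not depend on $\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi_0(y)$ be a cut-off function, equal to $1$ for $|y|\le30r$ and to
$0$ for $|y|\ge31r$. Put $\phi^0=m^{-2}\chi_0\varphi(my)e^{imx}$. Then (1)
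follows from \eqref{OS} and \eqref{dir}, because $e^{-|z|}\le\mu^{30}$ on
$\supp\chi_0'$.

The function $\tilde\Theta$ has to be repaired at the critical layers. For
$\lambda\in\Pi$ the function $W-\zeta$ is bounded away from zero outside any
fixed neighbourhood of $z_\pm$. Let $\chi_c$ be equal to $1$ near $z_\pm$
and supported in $|z-z_\pm|<\delta/4$. Denote the operator
$W-\zeta+i\hbar\xi\Lambda$ by $\mathcal T$. Then
$$
\chi_0\tilde\varphi-\mathcal T\big((1-\chi_c)\chi_0\tilde\Theta\big)
=r_c+O(\PP\mu^{30}),
$$
where $|r_c|\le\PP$ and $\supp r_c\subset\supp\chi_c$. Solve
$\mathcal Tv=r_c$ on the intervals $|z-z_\pm|<\delta/2$ with Dirichlet
conditions. On functions proportional to $e^{-imx}$ the operator
$ima\mathcal T$ coincides with $\lambda-U\partial_x-\eb\Delta$. So
$\|v\|\le\PP/\gamma$, and by Lemma \ref{L.loc} we can cut $v$ off in the
zone $\delta/3\le|z-z_\pm|\le2\delta/5$ with an error $O(\eb^\infty)$. Add
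the result to $(1-\chi_c)\chi_0\tilde\Theta$ and multiply by $e^{-imx}$.
This defines $Z$.

We have $Z=\tilde\Theta e^{-imx}$ on all kinks in $|y|\le40r$ and in the
window. Also
$$
(\lambda-U\partial_x-\eb\Delta)Z=ima\,\chi_0\tilde\varphi\,e^{-imx}
+O_{L^2}(\PP\mu^{30}).
$$
Integration by parts and the last two equations in \eqref{adj} give (2).

For (3), compare $\varphi_0$ and $\tilde\varphi_0$ with the solutions of the
problems in Lemma \ref{L.border} in which $W$, $\mathsf q$, $\zeta$ are
replaced by $b$, $b''$, $\zeta_0$. By the proof of that lemma the
differences are $o(1)$ in the norm $\|\cdot\|_*$. The comparison solutions
are real and $O(\delta^{1/2})$-close to $\varphi_*$ in this norm. To the
right of $\supp b$ they are therefore equal to $Ae^{-z}$ and
$\tilde Ae^{-z}$, with $A$ and $\tilde A$ positive and bounded away from $0$
and $\infty$.

In the window we have $e^{-z}=\mu^3(1+o(1))$ and
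$\Lambda\varphi=\Lambda\tilde\varphi=0$. There
$W-\zeta=-(V/a)(1+o(1))$, and the derivatives of $W$ are $O(\PP S)$.
Finally, $\tilde\Theta-\tilde\varphi/(W-\zeta)$ and its derivatives are
$O(\PP\hbar e^{-z})$. This gives (3).
\end{proof}

\section{Solvability of the auxiliary equation}\label{s4}

Let $\psi_2$ be smooth and real, supported in $|y|<40r$, with
$\|\psi_2\|_{C^3}\le\eb$. Consider the flow
\begin{equation}\label{psi}
\psi=\Psi_U+\eb\psi_1+\psi_2 .
\end{equation}
Its operator \eqref{L} is
\begin{equation}\label{W}
\LL=\LL_0+\mathcal W_1+B_{\psi_2},\qquad
\mathcal W_1:=\eb(B_{\psi_1}-q_{U_1}\partial_x).
\end{equation}
We study the auxiliary equation for a stream function $\phi$ and a number
$D$:
\begin{equation}\label{aux}
\LL\phi-DE=F,\qquad \ell(\phi)=s .
\end{equation}
In Case II the function $F$ is assumed to have zero mean.

\begin{theorem}\label{Th.aux}
Let $\eb$ be small and $\lambda\in\Pi$. Then \eqref{aux} has a unique
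solution with $\phi\in H^4$ for all $F\in L^2$ and $s\in\mathbb C$. If $F$
is supported in $|y|\le1$, then
\begin{equation}\label{poly}
|D|+\|\phi\|_{H^2(\Omega)}+\|\nabla\Delta\phi\|_{L^2(|y|\le1)}
\le\eb^{-2}(\|F\|+|s|).
\end{equation}
\end{theorem}

\begin{proof}
The problem is a compact perturbation of the biharmonic one, so it is
Fredholm of index zero. It suffices to prove the a priori estimate. We do so
first with $\LL_0$ in place of $\LL$, in four steps, and then add the
perturbation.

Introduce the weight
$$
\rho=\frac1{|q|+\gamma^2},\qquad \|\theta\|_\rho^2=\int\rho|\theta|^2dX .
$$
It satisfies $c\le\rho\le\gamma^{-2}$. Since $|\beta'|\le C\beta^{9/10}$ and
all kinks have length at least $1/\PP$, we have
$|\rho'|\le\PP\gamma^{-1/5}\rho$. Hence, for $\theta$ supported in
$|y|\le4$,
\begin{equation}\label{comm}
\eb\int|\nabla\rho||\nabla\theta||\theta|\,dX
\le o(1)\big(\eb\|\nabla\theta\|_\rho^2+\gamma\|\theta\|_\rho^2\big).
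\end{equation}
Let $\theta=\chi_*(y)\Delta\phi$, where $\chi_*=1$ for $|y|\le3$ and
$\chi_*=0$ for $|y|\ge4$. Put
$$
\mathsf N=\gamma\big(\|\theta\|_\rho+\sqrt\eb\|\nabla\theta\|_\rho+|D|\big),
\qquad \mathsf F=\|F\|_\rho+|s|,\qquad \mathsf Y=\mathsf N+\mathsf F .
$$
We shall prove that $\mathsf N\le C\mathsf F+o(1)\mathsf Y$. Norms of
Fourier coefficients are taken with the measure $\xi^{-1}dy$, and
$\|\cdot\|_J$ is the $L^2$-norm over $J$. We write $\nabla\theta_n$ for the
gradient of $\theta_ne^{inx}$.

{\it Step 1. Localization.} Multiply the equation by $\bar\phi$ and
integrate over $\Omega$. For $|y|\ge1$ we have $|U|\le C\eb$, and $U=0$ for
$y\ge1$. So the terms with $U$ and $q$ are bounded by
$$
C\|\nabla\phi\|\big(\|\nabla\phi\|+\|\theta\|+\eb\|\Delta\phi\|\big).
$$
Take real and imaginary parts and use $|\Imm\lambda|\ge\sigma_0/2\to\infty$.
We obtain
\begin{equation}\label{glob}
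\sigma_0\|\nabla\phi\|+\sqrt\eb\|\Delta\phi\|
\le C(\|\theta\|+\|F\|+|D|)\le C\mathsf Y/\gamma .
\end{equation}
For $1<|y|<5$ the function $\Delta\phi$ solves the homogeneous equation of
Lemma \ref{L.loc}. Hence
\begin{equation}\label{th}
(\lambda+U\partial_x-\eb\Delta)\theta-q\partial_x\phi=\hat F+DE,\qquad
\|\hat F-F\|_\rho=O(\eb^\infty)\mathsf Y .
\end{equation}

{\it Step 2. The modes $|n|<m_1$.} By \eqref{m},
$|\Imm\lambda+nU|\ge\sigma_0/2$ everywhere. Multiply the $n$-th mode of
\eqref{th} by $\rho\bar\theta_n$ and take real and imaginary parts. Using
\eqref{comm} and $|\rho q|\le1$, we get
$$
\|\theta_n\|_\rho+\sqrt\eb\|\nabla\theta_n\|_\rho
\le C\big(\|\hat F_n\|_\rho+\|n\phi_n\|_{[-1,1]}\big).
$$
By \eqref{glob}, these modes contribute at most
$C(\gamma+\sigma_0^{-1})\mathsf Y=o(1)\mathsf Y$ to $\mathsf N$.

{\it Step 3. The modes $|n|\ge m_1$ away from the amplifier.} Put
$$
M_n=\gamma\|\theta_n\|_\rho+\eb\|\phi_n\|_{[-3,3]}.
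$$
By \eqref{glob}, $\sum M_n^2\le C\mathsf Y^2$. On $[-3,3]$ we have
$\phi_n''-n^2\phi_n=\theta_n/\xi$. Cut $\phi_n$ off near $\pm3$ and use the
Green function $e^{-|n||y|}/(2|n|)$ together with $n^2e^{-|n|d_0}\le\eb$.
For any $J\subset[-2,2]$, with $d_0$-neighbourhood $J^+$, this gives
$$
n^2\|\phi_n\|_J+|n|\|\phi_n'\|_J\le C\|\theta_n\|_{J^+}+CM_n .
$$
Where $q=0$ we have $\rho=\gamma^{-2}$, so
\begin{equation}\label{flat}
\|\theta_n\|_{\{q=0\}}\le M_n .
\end{equation}
Therefore
\begin{equation}\label{ell}
n^2\|\phi_n\|_J+|n|\|\phi_n'\|_J\le C\cdot
\begin{cases}
M_n,&J=J_0,\\
\|\theta_n\|_K+M_n,&J=K,\\
M_n/\gamma,&J=[-2,2].
\end{cases}
\end{equation}

Multiply the $n$-th mode of \eqref{th} by $\rho\bar\theta_n$ and take the
real part. The only delicate term is
$\Ree\big(in\int\rho q\,\phi_n\bar\theta_n\,\xi^{-1}dy\big)$. If $\rho q$ is
replaced by $\mathsf s$, Rayleigh's cancellation applies:
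$$
\Ree\Big(in\int\mathsf s\,\phi_n(\bar\phi_n''-n^2\bar\phi_n)\,dy\Big)
=-\Ree\Big(in\int\mathsf s'\phi_n\bar\phi_n'\,dy\Big)=O(M_n^2).
$$
To estimate the error of this replacement, note that
$|\rho q-\mathsf s|\le\gamma^2\rho\le\gamma\rho^{1/2}$ outside $K$, that
$|\rho q-\mathsf s|\le1$ on $K$, and that $\rho q=\mathsf s=0$ for
$|y|\ge2$. By \eqref{ell} the error is at most
$$
\frac{CM_n^2}{\gamma|n|}+C(\|\theta_n\|_K+M_n)^2 .
$$
The function $E$ is supported inside the middle kink of the amplifier, where
$\rho\le\PP$. So its contribution is at most $\PP|D|\|\theta_m\|_K$. Using
\eqref{comm} and multiplying by $\gamma$, we arrive at
\begin{equation}\label{high}
\gamma^2\|\theta_n\|_\rho^2+\gamma\eb\|\nabla\theta_n\|_\rho^2
\le C\|\hat F_n\|_\rho^2+o(1)M_n^2
+\gamma\PP\big(\|\theta_n\|_K^2+\delta_{nm}|D|^2\big).
\end{equation}

{\it Step 4. The amplifier.} We claim that
\begin{equation}\label{K}
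|D|^2+\sum_{|n|\ge m_1}\|\theta_n\|_K^2\le\PP\,\mathsf Y^2 .
\end{equation}
Let $\chi_K$ be a cut-off function, equal to $1$ on $K$ and supported in a
$c/m$-neighbourhood of $K$ in which $|W-\zeta_0|\ge c$. Let $\mathsf d_n$ be
the infimum of $|\Imm\lambda+nU|$ over $\supp\chi_K$. Then
$\mathsf d_m\ge1/\PP$, and $\mathsf d_n\ge V|n-m|/2$ for $n\ne m$. Multiply
the $n$-th mode of \eqref{th} by
$\chi_K^2\operatorname{sgn}(\Imm\lambda+nU)\bar\theta_n$ and take the
imaginary part. Since $|q|\le Cam^2$ on $K$, we get
\begin{equation}\label{im}
\mathsf d_n\|\theta_n\|_K\le\PP\eb\|\nabla\theta_n\|+C\|\hat F_n\|
+Cam^2|n|\|\phi_n\|_K+C\delta_{nm}|D| .
\end{equation}
Here $\eb\|\nabla\theta\|\le C\mathsf Y$ and $am^2\to0$. For $n\ne m$ we
insert \eqref{ell} and absorb the term with $\|\theta_n\|_K$. This proves
the part of \eqref{K} with $n\ne m$.

For $n=m$ put $\varphi(z)=m^2\phi_m(z/m)$ and $\Theta=\Lambda\varphi$.
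Divide the equation, written in the form \eqref{OS}, by $W-\zeta$ on
$\supp\chi_K$. In $H^{-1}$ the viscous term is at most
$\PP\eb\|\nabla\theta_m\|$. Thus
$$
\chi_K\Theta=\chi_KQ\varphi+D\tilde h+O_{H^{-1}}(\PP\mathsf Y).
$$
By \eqref{flat}, $(1-\chi_K)\Theta=O_{L^2}(\PP\mathsf Y)$ on
$|y|\le r/4$. Let $\chi_1$ be equal to $1$ for $|y|\le r/8$ and to $0$ for
$|y|\ge r/4$. By \eqref{ell} with $J=J_0$, the commutator
$[\Lambda,\chi_1]\varphi$ is also $O_{L^2}(\PP\mathsf Y)$. Altogether,
$$
H(\chi_1\varphi)+D\tilde h=O_{H^{-1}}(\PP\mathsf Y),\qquad
\int h\chi_1\varphi\,dz=s .
$$
Lemma \ref{L.border} gives $|D|+\|\phi_m\|_K\le\PP\mathsf Y$. Now \eqref{im}
completes the proof of \eqref{K}.

Sum \eqref{high} over $n$ and use \eqref{K}, Step 2 and $\gamma\PP\to0$. We
obtain $\mathsf N\le C\mathsf F+o(1)\mathsf Y$, so
$\mathsf Y\le C\mathsf F$ for the operator $\LL_0$.

Finally, $(\mathcal W_1+B_{\psi_2})\phi$ is supported in $|y|\le1$. By
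\eqref{glob} its $\rho$-norm is at most
$$
C\eb\big(\|\nabla\theta\|_\rho+\gamma^{-1}\|\nabla\phi\|\big)
\le C\Big(\frac{\sqrt\eb}\gamma+\frac\eb{\gamma^2}\Big)\mathsf Y
\le C\kappa^3\mathsf Y .
$$
So this term can be moved to the right-hand side and absorbed, and
$\mathsf Y\le C\mathsf F$ holds for $\LL$ as well. Since
$\|F\|_\rho\le\|F\|/\gamma$ and $\gamma\ge\eb^{1/2}$, estimate \eqref{poly}
follows from this bound and \eqref{glob}.
\end{proof}

\section{The Lyapunov--Schmidt reduction}\label{s5}

Let $(\phi,D(\lambda))$ be the solution of \eqref{aux} with $F=0$ and $s=1$.
By Theorem \ref{Th.aux} the function $D$ is holomorphic in a neighbourhood
of $\Pi$. If $D(\lambda)=0$, then $\LL\phi=0$ and $\phi\ne0$, so $\lambda$
is an eigenvalue. We now choose $\psi_2$ so that $D$ has many zeros.

\begin{theorem}\label{Th.count}
For every small $\eb$ there exists a real function $\psi_2$, even and
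$\pi$-periodic in $x$, with zero mean in $x$ and supported in
$|y-3r|\le\kappa$, such that $\|\psi_2\|_{C^{N+4}}\le\eb^2$ and the flow
\eqref{psi} has at least
$$
\NN:=\lfloor\kappa^2/(2\gamma)\rfloor
=\lfloor\tfrac12\eb^{-1/2+5\alpha}\rfloor
$$
distinct eigenvalues in $\Pi$.
\end{theorem}

\begin{proof}
Put $k=\sigma_0\eb^{-1/4}$ and $d=\eb^{1/4}/\kappa$. By \eqref{scales},
\begin{equation}\label{small}
\frac1{kd}+\frac{kSd}\gamma+\frac{\eb k^2}\gamma\le\PP\kappa .
\end{equation}
Consider the frequencies
$$
\sigma_j=\sigma_0+j\gamma/\kappa,\qquad 1\le j\le\NN .
$$
They lie within $\kappa/2$ of $\sigma_0$. Choose an integer
$n_j\equiv m\pmod2$ with $|n_j-\sigma_j\eb^{-1/4}|\le1$, and put
$l_j=n_j-m$. Then $l_j$ is even, and $n_j$ and $l_j$ are both equal to
$k(1+o(1))$.

We have $U(3r)=\eb^{1/4}$, and $U'=S(1+o(1))$ in the window. So there is a
point $y_j$ with
$$
n_jU(y_j)=\sigma_j,\qquad |y_j-3r|\le2\kappa/\sigma_0 .
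$$
If $j\ne j'$ and $l_j=l_{j'}$, then
\begin{equation}\label{sep}
|y_j-y_{j'}|\ge\frac\gamma{2\kappa kS}=\frac d{2\sigma_0\kappa^2}>2d .
\end{equation}
We define the ripple by
$$
\psi_2=\tau\sum_{j=1}^\NN\chi_j(y)\cos(l_jx),\qquad
\chi_j(y)=\beta\Big(\frac{y-y_j}d\Big).
$$
With $\xi_*=e^{-6r}$, the amplitude $\tau>0$ is fixed by
\begin{equation}\label{tau}
\frac{m\tau^2k^3\xi_*^2A\tilde A\mu^6d\|\beta\|^2}{2V}=\gamma\mu^{24}.
\end{equation}
In particular $\tau\le\mu^9$. Hence $\|\psi_2\|_{C^3}\le\tau\eb^{-2}$, and
$\|\psi_2\|_{C^{N+4}}\le\eb^2$ by \eqref{m}. So Theorem \ref{Th.aux}
applies. We compute $D(\lambda)$ for $\lambda\in\Pi$ in two lemmata.

A function supported in $\supp\chi_j$ will be denoted by $o_j$ if its
derivative of each order $\mathfrak n\ge0$ is $o(d^{-\mathfrak n})$,
uniformly in $j$ and $\lambda$.

\begin{lemma}\label{L.resp}
There is a function $\phi^1=\sum_j\sum_{l=\pm l_j}\phi^1_{j,l}$ such that
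$\|\LL_0\phi^1+B_{\psi_2}\phi^0\|\le\mu^{30}$ and, with $n=m+l$,
\begin{equation}\label{phi1}
\phi^1_{j,l}=-\frac{i\tau\xi_*lA\mu^3}{2m(\lambda+inU(y_j))}
(\chi_j+o_j)e^{inx}.
\end{equation}
\end{lemma}

\begin{proof}
The function $\phi^0$ is harmonic in the window, so
$B_{\psi_2}\phi^0=\{\phi^0,\Delta\psi_2\}$. Consider the component
$\frac\tau2\chi_je^{ilx}$ of $\psi_2$. Since $kd\to\infty$, the leading term
of the bracket is $-\xi\phi^0_y\partial_x\Delta\psi_2$. By
Lemma \ref{L.modes}(3), this component contributes
$$
-\frac{i\tau\xi_*^2l^3A\mu^3}{2m}(\chi_j+o_j)e^{inx}
$$
to $B_{\psi_2}\phi^0$.

In the window $q=0$. On functions $v(y)e^{inx}$ with
$\supp v\subset\supp\chi_j$, we can therefore write
$$
\LL_0=-\xi(y_j)n^2(\lambda+inU(y_j))(1+\mathcal E),
$$
where $\mathcal E$ is a differential operator. Its terms come from four
sources: the variation of $\xi$, the operator $n^{-2}\partial_y^2$, the
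difference $n(U-U(y_j))$, and viscosity. The last two are divided by
$\lambda+inU(y_j)$, whose modulus is at least $\gamma/2$.

By \eqref{small}, if all derivatives of $v$ satisfy
$v^{(\mathfrak n)}=O(d^{-\mathfrak n})$, then
$(\mathcal Ev)^{(\mathfrak n)}=O(\PP\kappa d^{-\mathfrak n})$. A long enough
partial sum of the Neumann series for $(1+\mathcal E)^{-1}$ thus solves the
equation up to any prescribed power of $\eb$, and it preserves the support.
Its first term gives \eqref{phi1}.
\end{proof}

\begin{lemma}\label{L.D}
Uniformly for $\lambda\in\Pi$,
\begin{equation}\label{D}
\frac{D(\lambda)}{-i\mu^{24}}
=1+o(1)-\gamma\sum_{j=1}^\NN\frac{1+o(1)}{\lambda+i\sigma_j}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\phi^2=\phi-\phi^0-\phi^1$. The coefficients of $\mathcal W_1$ are
supported in $y<-40r$, so $\mathcal W_1\phi^0=\mathcal W_1\phi^1=0$. Also
$\ell(\phi^1)=0$ and $\|\phi^1\|_{C^3}\le\tau\eb^{-3}$. By Lemmata
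\ref{L.modes} and \ref{L.resp}, the pair $(\phi^2,D-D^0)$ solves \eqref{aux}
with $s=0$ and
$$
\|F\|\le\PP\mu^{30}+\|B_{\psi_2}\phi^1\|\le C\mu^{18}\eb^{-5}.
$$
Theorem \ref{Th.aux} then gives $\|B_{\psi_2}\phi^2\|\le C\mu^{27}\eb^{-9}$.

Multiply the equation $\LL\phi=DE$ by $Z$ and integrate. The term
$\mathcal W_1\phi$ drops out because the supports are disjoint. The term
$B_{\psi_2}\phi^0$ drops out because it has no mode $e^{imx}$. Using
Lemma \ref{L.modes}(2), \eqref{poly} and \eqref{m}, we find
\begin{equation}\label{red}
D=\tilde D+\frac1{2\pi ia}\int ZB_{\psi_2}\phi^1\,dX+O(\mu^{26}).
\end{equation}

For compactly supported $u$ and $v$, integration by parts gives the Reynolds
stress formula
\begin{multline*}
\int ZB_uv\,dX=\iint\xi\big[2Z_{xy}(u_xv_x-u_yv_y)\\
+(Z_{yy}-Z_{xx})(u_xv_y+u_yv_x)\big]dx\,dy+\mathcal R .
\end{multline*}
The remainder comes from differentiating $\xi$ and satisfies
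$|\mathcal R|\le C\int|\nabla Z||\nabla u||\nabla v|\,dX$. We apply the
formula to $v=\phi^1_{j,l}$ and to a component
$u=\frac\tau2\chi_{j'}e^{il'x}$ of $\psi_2$. The integral in $x$ vanishes
unless $l'=-l$. In that case \eqref{sep} shows that only $j'=j$ contributes.

By Lemma \ref{L.modes}(3), and since $kd\to\infty$ and $m\to\infty$, the
term $2\xi Z_{xy}u_xv_x$ dominates all the others. Inserting \eqref{phi1},
we get
$$
\int ZB_{\psi_2}\phi^1_{j,l}\,dX
=-\frac{\pi ma\tau^2l^3\xi_*^2A\tilde A\mu^6d\|\beta\|^2}
{V(\lambda+inU(y_j))}(1+o(1)).
$$
By \eqref{tau}, the corresponding term in \eqref{red} equals
$$
i\gamma\mu^{24}\,\frac{\operatorname{sgn}l+o(1)}{\lambda+inU(y_j)} .
$$
For $l=l_j$ the denominator is $\lambda+i\sigma_j$. For $l=-l_j$ we have
$n<0$, so the denominator has modulus at least $\sigma_0/2$. These latter
terms add up to $O(\NN\gamma\mu^{24})=o(\mu^{24})$. Lemma \ref{L.tune} now
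gives \eqref{D}.
\end{proof}

To finish the proof of the theorem, consider the discs
$$
|\lambda+i\sigma_j-\gamma|\le\gamma/2,\qquad 1\le j\le\NN .
$$
They are disjoint and lie in $\Pi$. On the $j$-th disc,
$$
\gamma\sum_{j'\ne j}\frac1{|\lambda+i\sigma_{j'}|}\le C\kappa\ln\NN\to0 .
$$
So on its boundary the right-hand side of \eqref{D} equals
$1-\gamma/(\lambda+i\sigma_j)+o(1)$. The function
$1-\gamma/(\lambda+i\sigma_j)$ is holomorphic in the disc, vanishes at the
centre, and has modulus at least $\frac13$ on the boundary. By Rouch\'e's
theorem, $D$ has a zero in each of the $\NN$ discs.
\end{proof}

\section{Main results}\label{s6}

We first show that the construction changes the force very little and keeps
it admissible.

\begin{theorem}\label{Th.step}
Let $g$ be admissible, $N\ge5$ and $\eta>0$. For every sufficiently small
$\nu$ there exists a nondegenerate $\psi$ such that
$F_{\nu^2}(\psi)$ is admissible and
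$$
\|F_{\nu^2}(\psi)-g\|_{C^N}<\eta,\qquad \|\nabla\psi\|_{C^3}<1,\qquad
\ind(\nu^{-1}\nabla^\perp\psi)\ge\nu^{-1+1/N}.
$$
\end{theorem}

\begin{proof}
Write $g=g_{U_0}+\tilde g$. By Lemma \ref{L.dense}, choose $\psi_1$ with
$\|B_{\Psi_{U_0}}\psi_1-\tilde g\|_{C^N}<\eta/2$. Choose $r$ and $P$ as in
Section \ref{s3}. Then take $V$ so small that $\|g_{VP}\|_{C^N}<\eta/2$ and
$\|\nabla\Psi_{U_0+VP}\|_{C^3}<1$. These norms refer to the original,
undilated variable.

Let $\eb=\nu^2$ and let $\psi_2$ be given by Theorem \ref{Th.count}. For
$\vartheta>0$ put
$$
\psi^\vartheta=\vartheta(\Psi_{\hat U}+\eb\psi_1+\psi_2)
+\vartheta^2\eb\Psi_{U_1}.
$$
For $\vartheta=1$ this is the flow \eqref{psi}.

The functions $\psi_1$ and $\psi_2$ have disjoint supports and zero mean in
$x$. The bracket $\{\psi_2,\Delta\psi_2\}$ is odd in $x$, so its mean
vanishes. By \eqref{U1}, the mean of $\{\psi_1,\Delta\psi_1\}$ cancels
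$g_{U_1}$. Hence the $x$-mean of $F_\eb(\psi^\vartheta)$ is exactly
$g_{\vartheta\hat U}$. The rest of $F_\eb(\psi^\vartheta)$ is $\pi$-periodic
in $x$ and compactly supported over the humps of $\hat U$.

Since $a=m^{-N-4}$, we have $\hat U\to U_0+VP$ in $C^{N+3}$ as $\eb\to0$.
Together with $\|\psi_2\|_{C^{N+4}}\le\eb^2$, this gives, for $\vartheta=1$,
$$
\psi^\vartheta\to\Psi_{U_0+VP}\ \text{ in }C^4,\qquad
F_\eb(\psi^\vartheta)\to g_{U_0}+g_{VP}+B_{\Psi_{U_0}}\psi_1\ \text{ in }C^N.
$$
So for small $\eb$, and $\vartheta$ close enough to $1$, the force is
admissible and the first two inequalities hold. The eigenvalues from Theorem
\ref{Th.count} have positive real parts, so they remain unstable for
$\vartheta$ near $1$. Their number is at least
$\frac13\nu^{-1+1/(2N)}\ge\nu^{-1+1/N}$.

Finally, $-\eb\Delta^2+B_{\psi^\vartheta}$ is a polynomial family of compact
perturbations of an invertible operator, and it is invertible at
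$\vartheta=0$. By the analytic Fredholm theorem it is invertible for all
$\vartheta\ne1$ close to $1$. We take $\psi=\psi^\vartheta$ for such a
$\vartheta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th.main}]
Let $\mathcal X$ be the closure of the set of admissible functions in
$C^\infty(\overline\Omega)$. It is a complete metric space which contains
$0$. All its elements are supported in the given disc and have zero mean.

Let $\mathcal O_N$ be the set of those $g\in\mathcal X$ for which there
exist $\nu<1/N$ and a nondegenerate solution of $F_{\nu^2}(\psi)=g$ with
$$
\|\nabla\psi\|_{C^3}<1,\qquad
\ind(\nu^{-1}\nabla^\perp\psi)\ge\nu^{-1+1/N}.
$$
This set is open. Indeed, for fixed $\nu$ the implicit function theorem in
$H^6$ continues $\psi$ to nearby $g$, and isolated eigenvalues depend
continuously on $\psi$. The set is dense by Theorem \ref{Th.step}, applied
with arbitrarily large values of $N$.

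By Baire's theorem $\bigcap_N\mathcal O_N$ is dense in $\mathcal X$. For $g$
in this intersection, the force $f=\nabla^\perp\Delta^{-1}g$ has the stated
equilibria. It is not zero, so $G$ is a constant multiple of $\nu^{-2}$. The
bound on the dimension follows from \eqref{low}.
\end{proof}

We now show that such equilibria cannot give a larger exponent on the torus.
The argument is the usual trace estimate in the enstrophy norm \cite{CFT},
combined with one more integration by parts.

\begin{proposition}\label{P.up}
In Case II let $\bar u$ be an equilibrium with $\|\bar u\|_{C^3}\le M/\nu$,
where $\nu<\frac12$. Then
$$
\ind(\bar u)\le C_M\,\nu^{-1}(\ln\tfrac1\nu)^{1/2}.
$$
\end{proposition}

\begin{proof}
Write $\bar u=\nu^{-1}\nabla^\perp\psi$ and $n=\ind(\bar u)$. Let
$\omega_j=\Delta\phi_j$, $1\le j\le n$, be an $L^2$-orthonormal basis of the
complex unstable subspace in the vorticity variable. We have
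$\Ree\int\{\psi,\omega_j\}\bar\omega_j\,dX=0$. Moreover,
$$
\Ree\int\{\phi_j,\Delta\psi\}\Delta\bar\phi_j\,dX
=-\Ree\int\nabla\bar\phi_j\cdot\{\phi_j,\nabla\Delta\psi\}\,dX,
$$
because the integral of $\{|\nabla\phi_j|^2,\Delta\psi\}$ vanishes. The
right-hand side is at most $CM\|\nabla\phi_j\|^2$ in modulus.

The trace of the linearization on the unstable subspace has nonnegative real
part. The $j$-th eigenvalue of $-\Delta$ is comparable to $j$. By the
variational principle,
$$
c\eb n^2\le\eb\sum_{j\le n}\|\nabla\omega_j\|^2
\le CM\sum_{j\le n}\|\nabla\phi_j\|^2\le C'M\ln(n+1).
$$
Since $\eb=\nu^2$, the claim follows.
\end{proof}

\begin{remark}
Theorem \ref{Th.step} holds for every small viscosity. The sequence $\nu_N$
appears only when the force is frozen, because the amplifier is tuned to the
value of $\nu$. We do not know whether one smooth force can give the
exponent $1/2$ with $\liminf$ in place of $\limsup$. By Proposition
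\ref{P.up}, a larger exponent for a fixed smooth force on the torus would
have to come from time-dependent solutions, or from equilibria with
$\nu\bar u$ unbounded in $C^3$.
\end{remark}

\end{document}
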